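\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ot}{\widetilde O}
\newcommand{\LM}{\mathsf{LM}}
\newcommand{\KS}{\mathsf{K}}
\newcommand{\blk}{\operatorname{blk}}
\title{Minimizing the Weight of Tardy Jobs on a Single Machine:\\
Reaching and Breaking the $P^{3/2}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the minimization of the total weight of tardy jobs on a single machine, a classical generalization of Knapsack. The algorithm of [Lawler and Moore 1969] takes $\Theta(P^2)$ time in the worst case, where $P$ is the total processing time. Recent work improved this bound when weights equal processing times, while the general problem was thought to be as hard as a $(\min,+)$-convolution of length $P$. We show that the right threshold is $P^{3/2}$. First, we give an elementary deterministic $O(P^{3/2})$ time algorithm. Second, we give an $\Ot(P^{2-2/(\alpha+2)})$ time algorithm, where $\Ot(m^\alpha)$, $\alpha\ge 4/3$, is the time of a $(\min,+)$-convolution of length $m$. For polynomially bounded weights this yields a randomized $O(P^{1.495})$ time algorithm. Third, we prove a converse: an $O(P^\beta)$ time algorithm computes $(\min,+)$-convolutions in $m^{1+2\beta/3+o(1)}$ time. Thus, the best possible saving over the exponent $3/2$ for scheduling equals, up to a constant factor, the best possible saving over the exponent $2$ for convolution.
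\end{abstract}

\section{Introduction}
\label{sec:intro}
An instance of the Minimum Tardy Weight (MTW) problem is a list of $n$ jobs, where job $j$ has a processing time $p_j$, a weight $w_j$ and a due date $d_j$, all positive integers. The jobs run one after another on one machine, and a job that completes later than its due date is \emph{tardy}. We look for an order in which the tardy jobs have the least total weight. In three-field notation this is $1||\sum w_jU_j$.

When all due dates are equal, MTW is the Knapsack problem, so it is NP-hard. Let $P=\sum_j p_j$ and $W=\sum_j w_j$. Lawler and Moore~\cite{LM69} solved MTW in $O(nP)$ time, and Sahni~\cite{S76} solved it in $O(nW)$ time. Since $n$ can be as large as $P$, the first bound is quadratic in $P$.

The special case $w_j=p_j$ has been settled. Bringmann et al.~\cite{BFHSW22} solved it in $\Ot(P^{7/4})$ time,\footnote{We write $\Ot(\cdot)$ to suppress polylogarithmic factors. Logarithms are binary.} Klein, Polak and Rohwedder~\cite{KPR23} in $\Ot(P^{5/3})$ time, Schieber and Sitaraman~\cite{SS23} in $\Ot(P^{7/5})$ time, and Fischer and Wennmann~\cite{FW25} in $\Ot(P)$ time. For general weights there are improvements in terms of other parameters~\cite{HMS24,JSW26} and for several machines~\cite{BHKS26}, but they do not improve on $P^2$ in the worst case. Indeed, it is stated in~\cite{KPR23,FW25} that an $O(P^{2-\varepsilon})$ time algorithm requires a subquadratic $(\min,+)$-convolution algorithm. The reductions behind this statement~\cite{CMWW19,KPS17} concern the capacity $t$ of a Knapsack instance, however, and their instances have $P=\Omega(t^2)$. They give no superlinear bound in $P$, and they leave the exponent of MTW anywhere between $1$ and $2$.

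We show that the barrier posed by $(\min,+)$-convolution is exactly $P^{3/2}$. An algorithm that only adds and compares weights solves MTW in $O(P^{3/2})$ time (Theorem~\ref{thm:simple}). Conversely, an $O(P^\beta)$ time algorithm for MTW with polynomially bounded weights computes convolutions of length $m$ in $m^{1+2\beta/3+o(1)}$ time (Theorem~\ref{thm:lower}). Hence every algorithm with an exponent below $3/2$ yields a truly subquadratic convolution algorithm. Such algorithms were recently discovered by Alman and Vassilevska Williams~\cite{AV26}, and we show that they also suffice. Given an $\Ot(m^\alpha)$ time convolution algorithm, $4/3\le\alpha\le2$, we solve MTW in $\Ot(P^{2-2/(\alpha+2)})$ time (Theorem~\ref{thm:fast}). The exponent $\alpha=1.9601\ldots$ of Zhou~\cite{Z26} gives $O(P^{1.495})$ time, whereas $O(P^{1.44})$ time would already improve that exponent. Extending the near-linear bound of~\cite{FW25} to general weights would compute convolutions in $m^{5/3+o(1)}$ time. All three results also hold with $W$ in place of $P$.

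Our starting point is the job bundling of Schieber and Sitaraman~\cite{SS23}, who observed that the due dates in a bundle matter only for a short range of starting times. Applying this recursively removes the due dates and leaves a Knapsack problem with an arbitrary initial vector. The recent subquadratic Knapsack algorithms~\cite{Z26,CMZ26} are stated for one target and no initial vector. To handle the initial vector we combine a proximity argument in the style of~\cite{CLMZ24,B24,J24} with a noncrossing property of optimal solutions, which lets a few probes locate the solutions for all targets. For the lower bound we show that due dates can write an arbitrary vector of length $N$ into the dynamic program, and read against another one, using jobs of total length only $N^{1+o(1)}$.

Section~\ref{sec:prelim} fixes notation and states the two known results that our reductions use. Section~\ref{sec:alg} presents the algorithm and Section~\ref{sec:lower} the lower bound. Section~\ref{sec:weight} treats the parameter $W$, and Section~\ref{sec:concl} lists open problems.

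\section{Preliminaries}
\label{sec:prelim}
Number the jobs so that $d_1\le\dots\le d_n$. For a set $S$ of jobs, $p(S)$ is its total processing time, or \emph{length}, and $w(S)$ is its total weight. The set $S$ is \emph{feasible from time $s$} if none of its jobs is tardy when they run in this order starting at $s$. It is \emph{feasible} if this holds for $s=0$. Solving MTW amounts to finding the largest weight of a feasible set~\cite{LM69}. As the due dates are sorted, $S$ is feasible if and only if
\begin{equation}\label{eq:feas}
p(S\cap\{1,\dots,j\})\le d_j\qquad\text{for every job $j$, whether or not $j\in S$.}
\end{equation}
Arithmetic on sums of input numbers takes unit time.

A \emph{vector} is indexed by an interval of integers and has entries in $\mathbb Z\cup\{-\infty\}$. Entries outside the interval are $-\infty$. The $(\max,+)$-convolution of $A$ and $B$ is
\[
(A\star B)[x]=\max_s\,\bigl(A[s]+B[x-s]\bigr).
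\]
It is equivalent to $(\min,+)$-convolution by a change of sign. We call $\alpha$ a \emph{convolution exponent} if vectors of length $m$ with entries bounded by any fixed polynomial in $m$ can be convolved in $\Ot(m^\alpha)$ time. Building on~\cite{AV26}, Zhou~\cite[Appendix~B]{Z26} obtains the exponent $1.99975$ deterministically and $1.9602$ with randomization. Our reductions are deterministic. A randomized subroutine is repeated to make its error polynomially small.

For an interval $I$ of jobs and an arbitrary set $X$ of jobs, define
\begin{align*}
\LM_I(A)[x]&=\max\{A[s]+w(S): S\subseteq I,\ s+p(S)=x,\ S\text{ is feasible from time }s\},\\
\KS_X(A)[x]&=\max\{A[s]+w(S): S\subseteq X,\ s+p(S)=x\}.
\end{align*}
The answer to MTW is the largest entry of $\LM_{\{1,\dots,n\}}(A)$, where $A$ has the single entry $A[0]=0$. We call the computation of $\KS_X(A)$ a \emph{knapsack step}. Its \emph{size} is $p(X)$ plus the length of $A$, and its weights may have either sign. Both operators distribute over entrywise maxima, and for a single job both take linear time. Also, $\KS_{X\cup Y}(A)=\KS_X(\KS_Y(A))$ for disjoint $X$ and $Y$, so a knapsack step may process its jobs in any order.

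The first result that we use follows from the SMAWK algorithm~\cite{SMAWK}.

\begin{lemma}[\cite{KP04,AT19}]\label{lem:equal}
A knapsack step of size $D$ whose jobs have equal processing times and are sorted by weight takes $O(D)$ time.
\end{lemma}

The second is the structure theorem for dense Subset Sum of Bringmann and Wellnitz. We state the form obtained by bounding the sum of the numbers by $mq$ in its thresholds.

\begin{lemma}[{\cite[Theorem~4.2]{BW21}}]\label{lem:dense}
There is a constant $c\ge1$ with the following property. Let $Y$ be a multiset of $m$ positive integers with sum $\Sigma$, each at most $q$ and each occurring at most $\mu$ times. Let $\lambda\ge c\log^3(2m)$. Suppose that $m^2\ge\lambda\mu q$ and that, for every integer $d>1$, more than $\lambda\mu q/m$ elements of $Y$ are not divisible by $d$. Then every integer in $[\lambda\mu q^2/m,\ \Sigma-\lambda\mu q^2/m]$ is a subset sum of $Y$.
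\end{lemma}

\section{The Algorithm}
\label{sec:alg}
\subsection{Recursive bundling}
A \emph{bundle} is an interval $I$ of jobs. Let $k$ be its first job. As in~\cite{SS23}, we use the fact that every subset of $I$ is feasible from any time $s\le d_k-p(I)$. Algorithm~\ref{alg:solve} handles these starting times by one knapsack step. Only $p(I)$ starting times remain, and it passes them to two smaller bundles.

\begin{algorithm}[ht]
\caption{\textsc{Solve}$(I,A)$}\label{alg:solve}
\begin{algorithmic}[1]
\State If $I$ is empty, return $A$. Otherwise, let $k$ be the first job of $I$.
\State Let $A'$ be the part of $A$ with indices at most $d_k-p(I)$.
\State Let $B$ be the part of $A$ with indices in $(d_k-p(I),\,d_k]$.
\State Split $I$ into consecutive parts $I_1,\{j\},I_2$ with $p(I_1),p(I_2)\le p(I)/2$.
\State $B\gets\textsc{Solve}(I_1,B)$;\quad $B\gets\LM_{\{j\}}(B)$;\quad $B\gets\textsc{Solve}(I_2,B)$.\label{line:rec}
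\State Return the entrywise maximum of $B$ and $\KS_I(A')$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:solve}
If all finite entries of $A$ have index at most $d_k$, then \textsc{Solve}$(I,A)$ returns $\LM_I(A)$.
\end{lemma}
\begin{proof}
The vector $A$ is the maximum of $A'$ and the initial $B$, and $\LM_I(A')=\KS_I(A')$. Further, $\LM_I=\LM_{I_2}\circ\LM_{\{j\}}\circ\LM_{I_1}$. By induction it remains to check the hypothesis for the two calls in Line~\ref{line:rec}. The first is immediate. In the second, the index of a finite entry is either at most $d_k$ or the completion time of a nontardy job of $I_1\cup\{j\}$. In both cases it is at most $d_j$, and hence at most every due date in $I_2$.
\end{proof}

\begin{theorem}\label{thm:simple}
MTW can be solved deterministically in $O(P^{3/2})$ time.
\end{theorem}
\begin{proof}
Run \textsc{Solve} on all the jobs and the vector with the single entry $A[0]=0$. Throughout Line~\ref{line:rec} the indices of $B$ lie in $(d_k-p(I),\,d_k+p(I)]$. Thus there are at most $2^h$ calls at depth $h\le\log P+1$, and each performs one knapsack step of size $O(P/2^h)$ and $O(P/2^h)$ further work. A knapsack step of size $D$ has at most $\sqrt{2D}$ distinct processing times, so it takes $O(D^{3/2})$ time by Lemma~\ref{lem:equal}, including sorting. The total is $\sum_h 2^h\cdot O((P/2^h)^{3/2})=O(P^{3/2})$.
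\end{proof}

\subsection{The structure of a knapsack step}
Fix a convolution exponent $\alpha\in[4/3,2]$ and a knapsack step of size $D$ whose numbers are bounded by a polynomial in $D$. Set
\[
b=\lceil D^{\alpha/(\alpha+2)}\rceil,\qquad \lambda=c\log^3(2D),\qquad \kappa=\lceil16\lambda D/b^2\rceil .
\]
Our goal is $\Ot(bD)$ time. Since $b\ge D^{2/5}$, for $D$ above a constant we have
\begin{equation}\label{eq:param}
b\ge100\,\kappa\log D\qquad\text{and}\qquad \kappa D/b^2=\Ot(b).
\end{equation}
Shift and pad $A$ so that both it and the result are indexed by $[0,D)$. Replace its infinite entries by a sufficiently negative number of polynomial size, and restore them at the end. Intermediate entries with larger indices can be discarded.

Call a processing time \emph{common} if it is at most $b$, or if the jobs with this processing time have total length at least $D/b$. There are at most $2b$ common processing times, and Lemma~\ref{lem:equal} handles their jobs in $\Ot(bD)$ time. Partition the other jobs into $O(\log D)$ \emph{classes}, each with processing times in $(q/2,q]$ for a power of two $q$, where $b<q\le D$. We process the classes one after another, so from now on we fix one class. It has at most $2D/q$ jobs, and each processing time occurs at most $\mu=2D/(bq)$ times.

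Write $\gcd(X)$ for the greatest common divisor of the processing times in $X$. Call $X$ \emph{$r$-stable} if deleting at most $r$ jobs cannot change $\gcd(X)$.

\begin{lemma}\label{lem:stable}
Let $X$ and $X'$ be subsets of the class.
\begin{enumerate}
\item[(i)] If $|X|>r(\log D+1)$, then in $\Ot(|X|+q)$ time we can make $X$ $r$-stable by deleting at most $r\log D$ jobs.
\item[(ii)] If $X$ is $\kappa$-stable and $|X|\ge b/8$, then $\gcd(X)\le\kappa$, and every multiple of $\gcd(X)$ in $[\kappa q,\ p(X)-\kappa q]$ is the length of a subset of $X$.
\item[(iii)] If $|X|\ge b/4$ and $|X'|\ge3\kappa$, then $X$ and $X'$ have nonempty subsets of equal length.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) While a proper multiple of $\gcd(X)$ divides all but at most $r$ of the processing times, delete the exceptions. A sieve over $1,\dots,q$ finds such a multiple. Each round at least doubles $\gcd(X)$, so there are at most $\log D$ rounds.

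(ii) Let $Q=\gcd(X)$. We have $\lambda\mu q/|X|\le\kappa\le|X|$. Since $|X|\le\mu q/Q$, this gives $Q\le\kappa$. Together with stability, it also shows that Lemma~\ref{lem:dense} applies to the processing times divided by $Q$, which are at most $q/Q$. Multiplying its conclusion by $Q$ proves the claim.

(iii) By (i) and~\eqref{eq:param}, $X$ has a $\kappa$-stable subset $Y$ with at least $b/8$ jobs. Let $Q=\gcd(Y)\le\kappa$. Any $Q$ integers contain a nonempty subset whose sum is divisible by $Q$. Extracting such subsets repeatedly from $3\kappa$ jobs of $X'$, we collect more than $2\kappa$ jobs whose length is a multiple of $Q$. This length lies in $[\kappa q,3\kappa q]$. As $p(Y)\ge bq/16\ge4\kappa q$, it is also the length of a subset of $Y$, by (ii).
\end{proof}

Sort the class by nonincreasing ratio $w_j/p_j$. Cut it into \emph{blocks} $X_1,\dots,X_G$ of $b$ consecutive jobs, leaving fewer than $b$ jobs over. Note that $G\le 2D/(bq)\le2D/b^2$. Make each block $7\kappa$-stable by Lemma~\ref{lem:stable}(i). By~\eqref{eq:param} only $\Ot(b)$ jobs are left over or deleted, and we process them one at a time in $\Ot(bD)$ total time. It remains to compute $\KS_X(A)$ for $X=X_1\cup\dots\cup X_G$, where we may assume $G\ge1$.

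Even after the deletion of $6\kappa$ further jobs, a block is $\kappa$-stable, has the same gcd, and has at least $b/2$ jobs and hence length more than $bq/4$. Let
\[
Q_i=\gcd(X_i)\le\kappa,\qquad L_i=p(X_1\cup\dots\cup X_i),\qquad \Lambda=bq/16 .
\]
The number $\Lambda$ is an integer, and $G\Lambda\le D$. Blocks with indices outside $1,\dots,G$ are empty. Let $F[t]$ be the largest weight of a subset of $X$ of length exactly $t$. Say that $S\subseteq X$ \emph{breaks at} $i$ if it omits fewer than $3\kappa$ jobs of $X_1\cup\dots\cup X_{i-2}$ and contains fewer than $3\kappa$ jobs of $X_{i+2}\cup\dots\cup X_G$.

\begin{lemma}\label{lem:prox}
If $L_{i-1}\le t\le L_i$ and $F[t]$ is finite, then $F[t]$ is attained by a set that breaks at $i$.
\end{lemma}
\begin{proof}
Among the sets attaining $F[t]$, let $S$ minimize $\sum_{j\in S}p_j\cdot\mathrm{rank}(j)$, where ranks refer to the order by ratio. Replacing a nonempty subset of $S$ by unused jobs of the same total length, all of which precede it, would lose no weight and decrease this sum. So no such exchange exists.

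Suppose that $S$ contains $3\kappa$ jobs after $X_{i+1}$. The unused jobs in $X_1\cup\dots\cup X_{i+1}$ have length at least $L_{i+1}-t\ge p(X_{i+1})>bq/4$, so there are at least $b/4$ of them. Lemma~\ref{lem:stable}(iii) then gives an exchange. Similarly, suppose that $S$ omits $3\kappa$ jobs before $X_{i-1}$. The jobs of $S$ in $X_{i-1}\cup\dots\cup X_G$ have length at least $t-L_{i-2}\ge p(X_{i-1})>bq/4$, and again there is an exchange.
\end{proof}

For an index $x$, let $s(x)$ be the smallest $s$ that maximizes $A[s]+F[x-s]$. Let $\blk(x)$ be the smallest $i\ge1$ with $x-s(x)\le L_i$. Since $A$ is arbitrary, $\blk$ need not be monotone, and it may differ widely at adjacent indices. The next lemma limits its upward jumps within suitable residue classes.

\begin{lemma}\label{lem:cross}
Let $1\le u\le v\le G$, and let $x-x'$ be a multiple of $\gcd(Q_u,\dots,Q_v)$ in $[\Lambda,3\Lambda]$. Then $\blk(x')\le u-2$ and $\blk(x)\ge v+2$ cannot both hold.
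\end{lemma}
\begin{proof}
Suppose that both hold. Let $S$ and $S'$ be the sets given by Lemma~\ref{lem:prox} for the lengths $x-s(x)$ and $x'-s(x')$, breaking at $\blk(x)$ and $\blk(x')$. All but at most $6\kappa$ jobs of $X_u\cup\dots\cup X_v$ lie in $S\setminus S'$.

We first find $Y\subseteq S\setminus S'$ of length $x-x'$. Choose distinct $i_0,\dots,i_h\in[u,v]$, with $h\le\log D$, such that $Q_{i_0},\dots,Q_{i_h}$ have the same gcd as $Q_u,\dots,Q_v$. There are multiples $y_r$ of $Q_{i_r}$, for $1\le r\le h$, whose sum is congruent to $x-x'$ modulo $Q_{i_0}$. Each $y_r$ may be changed by multiples of $Q_{i_0}Q_{i_r}\le\kappa q$, so we can take $y_r\in[\kappa q,2\kappa q]$. Then $y_0=x-x'-\sum_{r\ge1}y_r$ is a multiple of $Q_{i_0}$. By~\eqref{eq:param}, all of $y_0,\dots,y_h$ lie in $[\kappa q,\ bq/4-\kappa q]$. Lemma~\ref{lem:stable}(ii) gives a subset of $X_{i_r}\cap(S\setminus S')$ of length $y_r$ for each $r$. Let $Y$ be their union.

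Now $(s(x),S\setminus Y)$ is a solution for index $x'$, and $(s(x'),S'\cup Y)$ is a solution for index $x$. Their values add up to $\KS_X(A)[x]+\KS_X(A)[x']$, so both are optimal. The minimality of $s(x)$ and $s(x')$ gives $s(x)=s(x')$, and hence $p(S)-p(S')=x-x'\le3\Lambda$. On the other hand $p(S)-p(S')\ge L_u-L_{u-1}>4\Lambda$, a contradiction.
\end{proof}

For $1\le i\le G$, let $N_i=X_{i-1}\cup X_i\cup X_{i+1}$ and $R_i=\gcd(N_i)\le\kappa$. Consider an index $x$ and let $a=\blk(x)$. We say that $x$ is
\begin{itemize}
\item \emph{low for $i$} if $a\le i-4$ and $\gcd(Q_{a+2},\dots,Q_{i-2})$ divides $R_i$;
\item \emph{high for $i$} if $a\ge i+4$ and $\gcd(Q_{i+2},\dots,Q_{a-2})$ divides $R_i$;
\item \emph{neutral for $i$} otherwise.
\end{itemize}

\begin{lemma}\label{lem:types}
(i) Let $x-x'$ be a multiple of $R_i$ in $[\Lambda,3\Lambda]$. If $x'$ is low for $i$, then $\blk(x)<i$. If $x$ is high for $i$, then $\blk(x')>i$.
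(ii) Every index is neutral for $O(\log D)$ values of $i$.
\end{lemma}
\begin{proof}
For (i), apply Lemma~\ref{lem:cross} with $(u,v)=(\blk(x')+2,\,i-2)$ and with $(u,v)=(i+2,\,\blk(x)-2)$, respectively. For (ii), let $a=\blk(x)$ and scan $Q_{a+2},Q_{a+3},\dots$ while keeping their gcd. This gcd drops at most $\log D$ times. If $i\ge a+4$ and $x$ is not low for $i$, then a drop occurs at $Q_{i-1}$, $Q_i$ or $Q_{i+1}$. So there are at most $3\log D$ such $i$. The case $i\le a-4$ is symmetric, and at most seven values of $i$ remain.
\end{proof}

\subsection{A faster knapsack step}
For each $i$ we handle the jobs outside $N_i$ by one convolution. The jobs of $N_i$ are processed one at a time, but only near indices $x$ that may have $\blk(x)=i$.

To prepare the convolution, we compute a vector $F_i$ on the indices within $3\kappa q$ of $L_{i-2}$. Start with the single entry that represents the set $X_1\cup\dots\cup X_{i-2}$. Go through the jobs outside $N_i$ and update the vector by optionally removing the job (if it precedes $N_i$) or adding it (if it follows $N_i$), discarding indices out of range. Each finite $F_i[t]$ is the weight of a subset of $X\setminus N_i$ of length $t$. If $S$ breaks at $i$, the updates leading to $S\setminus N_i$ stay in range. Hence Lemma~\ref{lem:prox} gives
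\begin{align}
\KS_{N_i}(F_i)[t]&=F[t] &&\text{for }L_{i-1}\le t\le L_i,\label{eq:F}\\
\KS_{N_i}(A\star F_i)[x]&\le\KS_X(A)[x] &&\text{with equality if }\blk(x)=i.\label{eq:A}
\end{align}

Pad $A$ with finite entries so that its length is a multiple of $\Lambda$, and cut its indices into \emph{segments} of length $\Lambda$. The first $\kappa$ indices of each segment are \emph{probes}. An \emph{$i$-cell} is the intersection of a segment with a residue class modulo $R_i$. It contains at least $\lfloor\kappa/R_i\rfloor\ge\kappa/(2R_i)$ probes. The cell is \emph{neutral} if all its probes are neutral for $i$. Otherwise, we pick one probe that is not, and call the cell \emph{low} or \emph{high} accordingly.

The \emph{neighbors} of a cell are the cells of the same residue class two segments to the left and two segments to the right, when these exist. Indices in neighboring cells differ by a multiple of $R_i$ in $[\Lambda,3\Lambda]$. A cell is \emph{active} unless it has a low left neighbor or a high right neighbor.

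\begin{algorithm}[ht]
\caption{Computing $\KS_X(A)$}\label{alg:step}
\begin{algorithmic}[1]
\State Compute $F_1,\dots,F_G$, and obtain $F$ from~\eqref{eq:F}.\label{line:F}
\State For every probe $x$, find $s(x)$ and $\blk(x)$ by trying all $s$.\label{line:probe}
\State Initialize all entries of $C$ to $-\infty$.
\For{$i=1,\dots,G$}
  \State Compute $A_i=A\star F_i$.\label{line:conv}
  \For{every active $i$-cell}
    \State Set $C[x]\gets\max\{C[x],\ \KS_{N_i}(A_i)[x]\}$ for all $x$ in the cell.\label{line:cell}
  \EndFor
\EndFor
\State Return $C$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:correct}
Algorithm~\ref{alg:step} returns $\KS_X(A)$.
\end{lemma}
\begin{proof}
If $\blk(x)=i$, then the $i$-cell containing $x$ is active, by Lemma~\ref{lem:types}(i). The claim follows from~\eqref{eq:A}.
\end{proof}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:step} runs in $\Ot(bD)$ time.
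\end{lemma}
\begin{proof}
In Line~\ref{line:F}, each $F_i$ takes $O((D/q)\cdot\kappa q)$ time, and each $\KS_{N_i}(F_i)$ takes $O(b\cdot bq)$ time. The total is $O(G\kappa D+bD)$, which is $\Ot(bD)$ by~\eqref{eq:param}. There are $O(\kappa D/\Lambda)=\Ot(b)$ probes, so Line~\ref{line:probe} takes $\Ot(bD)$ time. Classifying all cells takes $\Ot(G^2+Gb)$ time. In Line~\ref{line:conv} we cut $A$ into pieces of length $\kappa q\le D$ and convolve each with $F_i$. Since $q>b$ and $\alpha\le2$, the total over all $i$ is
\[
\Ot\bigl(G\cdot D\cdot(\kappa q)^{\alpha-1}\bigr)
=\Ot\Bigl(D\cdot\frac{D^\alpha q^{\alpha-2}}{b^{2\alpha-1}}\Bigr)
=\Ot\Bigl(D\cdot\frac{D^\alpha}{b^{\alpha+1}}\Bigr)=\Ot(bD).
\]

Consider Line~\ref{line:cell}. The set $N_i$ has at most $3b$ jobs, their processing times are multiples of $R_i$, and $p(N_i)\le48\Lambda$. So the values in one cell depend on $O(\Lambda/R_i)$ entries of $A_i$, all in one residue class. Adding the jobs one at a time on these entries takes $O(b\Lambda/R_i)$ time.

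It remains to count the active cells. The neighbor relation arranges the $i$-cells in at most $2R_i$ chains. Consider a chain with $z$ neutral cells. By Lemma~\ref{lem:types}(i), a low cell is never directly followed by a high cell. Hence a neutral cell lies between any two places where a high cell is directly followed by a low one, and there are at most $z+1$ such places. At most $3z+2$ cells are neutral, have a neutral neighbor, or end the chain. Any other active cell has a high left neighbor and a low right neighbor, so it belongs to one of these places. The chain thus has at most $5z+4$ active cells.

Let $z_i$ be the number of neutral $i$-cells. The total time of Line~\ref{line:cell} is
\[
\sum_i O\bigl((z_i+R_i)\cdot b\Lambda/R_i\bigr)=O\Bigl(b\Lambda\sum_i z_i/R_i+b\Lambda G\Bigr).
\]
At least $z_i\kappa/(2R_i)$ probes are neutral for $i$. By Lemma~\ref{lem:types}(ii) these numbers add up to $O((\kappa D/\Lambda)\log D)$. Therefore $\sum_i z_i/R_i=O((D/\Lambda)\log D)$, and the time is $O(bD\log D)$.
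\end{proof}

\begin{theorem}\label{thm:fast}
If $\alpha\in[4/3,2]$ is a convolution exponent, then MTW with weights bounded by a polynomial in $P$ can be solved in $\Ot(P^{2-2/(\alpha+2)})$ time. In particular, it can be solved in $O(P^{1.495})$ time with high probability, and in $O(P^{1.49997})$ time deterministically.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:solve}. Perform the knapsack steps of size at most $\sqrt P$ as in Theorem~\ref{thm:simple}. Their sizes add up to $O(P)$ at each depth, so they take $\Ot(P^{5/4})$ time. In a step of size $D>\sqrt P$ all numbers are polynomial in $D$. By Lemmas~\ref{lem:correct} and~\ref{lem:time}, applied to each class, it takes $\Ot(bD)=\Ot(D^{\gamma})$ time, where $\gamma=2-2/(\alpha+2)\ge7/5$. Summing over the depths gives $\Ot(P^\gamma)$. The two stated bounds use $\alpha=1.9602$ and $\alpha=1.99975$.
\end{proof}

\section{The Lower Bound}
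\label{sec:lower}
Let $A$ and $C$ be indexed by $[0,N)$ and let $B$ be indexed by $[0,M)$, where $M\le\sqrt N$. We encode the value
\[
\Phi(A,B,C)=\max\{A[i]+B[j]+C[i+j] : i\ge0,\ 0\le j<M,\ i+j<N\}
\]
in one MTW instance. We can afford a job of length about $j$ for each entry $B[j]$. Doing the same for $A$ and $C$ would make $P$ quadratic in $N$. Instead, we build an index digit by digit, and use due dates to let a short job verify the digits chosen before it.

Let $k=\lceil\sqrt{\log N}\rceil$, $h=\lceil N^{1/k}\rceil$, $\rho=2k+1$ and $Z=\rho^{2k+1}$. All of these are $N^{o(1)}$. Let $\tau_0,\dots,\tau_{k-1}$ be positive integers, called \emph{tags}, whose sum is less than $Z$. The \emph{ladder} with these tags has a job $(\ell,y)$ for every \emph{level} $\ell\in[0,k)$ and every multiple $y\in[0,N)$ of $h^\ell$. With $g=y\bmod h^{\ell+1}$, this job has
\[
\text{length } Zg+\tau_\ell,\qquad
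\text{due date } Zy+\sum_{m\ge\ell}\tau_m,\qquad
\text{penalty } 2^\ell y-(2^{\ell+1}-1)g .
\]
The due dates are distinct, and the penalties have absolute value at most $2^kN$. Level $\ell$ has $O(N/h^\ell)$ jobs of length at most $Zh^{\ell+1}$, so the total length of the ladder is $O(khZN)=N^{1+o(1)}$.

For $0\le i<h^k$, let $i_\ell$ be $i$ rounded down to a multiple of $h^\ell$. For $i<N$, the \emph{path} of $i$ is the set $\{(\ell,i_\ell):0\le\ell<k\}$.

\begin{lemma}\label{lem:ladder}
The path of $i$ is feasible, has length $Zi+\sum_\ell\tau_\ell$, and has total penalty $0$. Every feasible set with exactly one job of each level that is not a path has total penalty at least $1$.
\end{lemma}
\begin{proof}
Consider a set with one job $(\ell,y_\ell)$ of each level. Let $g_\ell=y_\ell\bmod h^{\ell+1}$ and $i=\sum_\ell g_\ell$. Each $g_\ell$ is $h^\ell$ times a digit in base $h$, so $i_\ell=\sum_{m\ge\ell}g_m$. The total penalty is therefore
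\[
\sum_\ell 2^\ell\,(y_\ell-i_\ell).
\]
For a path this is $0$. If a path runs in order of decreasing level, each job completes exactly at its due date. This proves the first claim.

Now suppose that the set is feasible and is not a path. Let $m$ be the highest level with $y_m\ne i_m$. Since $y_{k-1}=g_{k-1}=i_{k-1}$, we have $m<k-1$. The jobs of levels above $m$ are all due by the due date of $(m+1,i_{m+1})$, and they fill all the time up to it. So the other jobs are due later. As the tags add up to less than $Z$, this means that $y_\ell\ge i_{m+1}$ for all $\ell\le m$. Thus $y_\ell-i_\ell>-h^{m+1}$ for all $\ell\le m$. Moreover, $y_m-i_m$ is a nonzero multiple of $h^{m+1}$, so it is at least $h^{m+1}$. The total penalty is at least $h^{m+1}(2^m-\sum_{\ell<m}2^\ell)\ge1$.
\end{proof}

\begin{lemma}\label{lem:encode}
Suppose that the entries of $A,B,C$ are integers in $[-U,U]$, where $U\ge1$. In $N^{1+o(1)}$ time we can construct a number $w_0$ and an MTW instance, with $N\le P\le N^{1+o(1)}$ and weights at most $UN^{2+o(1)}$, in which the largest weight of a feasible set is $w_0+\Phi(A,B,C)$.
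\end{lemma}
\begin{proof}
\textbf{Jobs.} The \emph{writers} are the jobs of the ladder with tags $\rho^k,\dots,\rho^{2k-1}$. For each $j\in[0,M)$ there is a \emph{selector} of length $Zj+\rho^{2k}$. The \emph{readers} are the jobs of the ladder with tags $\rho^0,\dots,\rho^{k-1}$. Since $M^2\le N$, the total length is $N^{1+o(1)}$. Let $\sigma$ and $\sigma'$ be the sums of the writer tags and of the reader tags.

\smallskip\noindent\textbf{Due dates.} The writers keep their due dates. The second ladder is used in reverse. Let $\delta_1<\dots<\delta_m$ be its due dates and let $\delta_0=0$. Number the readers accordingly, and let $R_r$ be the total length of readers $1,\dots,r$. Put
\[
T=R_m+\sigma+\rho^{2k}-\sigma',\qquad e_r=T-R_{r-1}+\delta_{r-1}\quad(1\le r\le m+1).
\]
Reader $r$ gets the due date $e_r$, and every selector gets $e_{m+1}$.

Every ladder job lies on a path, in which it starts at time $0$ or at an earlier due date and completes at its own due date. Hence $\delta_r-\delta_{r-1}\le R_r-R_{r-1}$, and so $T=e_1\ge e_2\ge\dots\ge e_{m+1}$. Also, $e_{m+1}=Z(N-1)+\sigma+\rho^{2k}$ exceeds the due dates of the writers. The writers, the selectors, and readers $m,m-1,\dots,1$ are thus in order of due date, and every feasible set has length at most $T$.

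The \emph{marked} jobs of a set $S$ are the writers and selectors in $S$ and the readers not in $S$. Suppose that $p(S)=T$, and let $Y_r$ be the length of the marked readers among $1,\dots,r$. Condition~\eqref{eq:feas} for reader $r+1$, or for the last selector if $r=m$, reads $T-(R_r-Y_r)\le e_{r+1}$, that is, $Y_r\le\delta_r$. The conditions for the other selectors follow from that for the last one. We conclude:
\begin{quote}
$(*)$ A set of length $T$ is feasible if and only if its marked writers and its marked readers are feasible sets in their respective ladders.
\end{quote}

\noindent\textbf{Weights.} The \emph{value} of writer $(0,y)$ is $A[y]$, that of selector $j$ is $B[j]$, and that of reader $(0,y)$ is $C[y]$. All other jobs have value $0$, and selectors have penalty $0$. Let $V=U+7U\cdot2^kN$, $H=(2k+6)V$ and $H'=(2k+2)H$. The \emph{score} of a job is
\[
v=\text{value}-7U\cdot\text{penalty}-H\ \in\ [-H-V,\,-H+V].
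\]
A writer or selector of length $p$ gets weight $H'p+v$, and a reader gets weight $H'p-v$. These weights are positive and at most $UN^{2+o(1)}$. For every set $S$,
\[
w(S)=H'p(S)+v(S)-v_0,
\]
where $v(S)\le0$ is the total score of its marked jobs and $v_0$ is the total score of all readers.

\smallskip\noindent\textbf{The optimum.} For $i+j<N$, let $S_{ij}$ be the set whose marked jobs are the writer path of $i$, selector $j$, and the reader path of $i+j$. It has length $T$, it is feasible by $(*)$, and
\[
v(S_{ij})=A[i]+B[j]+C[i+j]-(2k+1)H .
\]
We show that an optimal set $S$ has this form. Comparing it with $S_{00}$, and using $H'>(2k+1)H+3U$, we get
\[
p(S)=T\qquad\text{and}\qquad v(S)\ge-(2k+1)H-3U .
\]
Since $(2k+2)(H-V)>(2k+1)H+3U$, the set $S$ has at most $2k+1$ marked jobs. Let $n_a$ of them have the tag $\rho^a$, where the selectors have the tag $\rho^{2k}$. Modulo $Z$, the equation $p(S)=T$ becomes
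\[
\sum_{a=k}^{2k}(n_a-1)\rho^a-\sum_{a=0}^{k-1}(n_a-1)\rho^a\equiv0 \pmod{\rho^{2k+1}}.
\]
If $a$ were the smallest index with $n_a\ne1$, then $\rho$ would divide $n_a-1$, although $|n_a-1|<\rho$. So $S$ marks one selector and one job of each level of each ladder. If the marked jobs of either ladder were not a path, then $(*)$ and Lemma~\ref{lem:ladder} would give $v(S)\le3U-7U-(2k+1)H$, which is too small. Thus the marked jobs are the writer path of some $i$, a selector $j$, and the reader path of some $i'$. Finally, $p(S)=T$ gives $i'=i+j$. The lemma holds with $w_0=H'T-(2k+1)H-v_0$.
\end{proof}

We pass from $\Phi$ to a full convolution by the technique of Vassilevska Williams and Williams~\cite{VW18}, which was adapted to convolutions in~\cite{CMWW19}. Here the pieces have unequal lengths.

\begin{theorem}\label{thm:lower}
Suppose that MTW with polynomially bounded weights can be solved in $O(P^\beta)$ time, where $\beta\ge1$. Then the $(\min,+)$-convolution of two vectors of length $m$ with polynomially bounded entries can be computed in $m^{1+2\beta/3+o(1)}$ time.
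\end{theorem}
\begin{proof}
Let $A$ and $B$ have entries in $[-U,U]$. We find all entries of $A\star B$ by simultaneous binary search. In each of its $O(\log U)$ rounds we have thresholds $\theta[x]\in[-2U,2U]$ and must report all $x$ with $(A\star B)[x]\ge\theta[x]$.

Let $M=\lceil m^{1/3}\rceil$ and $N=M^2+M$. Cut $A$ into pieces of length $M^2$ and $B$ into pieces of length $M$. Consider a pair of pieces $A',B'$ that start at $i_0,j_0$. Index them from $0$ and pad them with $-5U$ to lengths $N$ and $M$. For $0\le y<N$, let $C[y]=-\theta[i_0+j_0+y]$ if this index exists and has not been reported, and let $C[y]=-5U$ otherwise. Then $\Phi(A',B',C)\ge0$ exactly when this pair meets the threshold of an unreported index. To find such an index, multiply all entries by $N$ and add $y$ to $C[y]$; the maximum, taken modulo $N$, is then a maximizing $y$. We report it and repeat until $\Phi(A',B',C)<0$.

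There are $O(m)$ pairs and $O(m)$ reports, so a round evaluates $\Phi$ only $O(m)$ times. By Lemma~\ref{lem:encode} each evaluation takes $N^{\beta+o(1)}=m^{2\beta/3+o(1)}$ time.
\end{proof}

\begin{corollary}\label{cor:exponent}
Let $2-\delta$ be the infimum of the convolution exponents. The infimum $\beta$ of the exponents of $P$ achievable for MTW with polynomially bounded weights satisfies
\[
\frac32-\frac{3\delta}2\ \le\ \beta\ \le\ \frac32-\frac\delta{10}.
\]
\end{corollary}
\begin{proof}
Theorem~\ref{thm:lower} gives $2-\delta\le1+2\beta/3$. If $\delta\le2/3$, Theorem~\ref{thm:fast} gives $\beta\le3/2-\delta/(8-2\delta)$. If $2/3<\delta\le1$, it gives $\beta\le7/5$.
\end{proof}

\section{The Total Weight as a Parameter}
\label{sec:weight}
\begin{theorem}
Theorems~\ref{thm:simple}, \ref{thm:fast} and~\ref{thm:lower} also hold with $W$ in place of $P$, with the polynomial bound imposed on processing times instead of weights.
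\end{theorem}
\begin{proof}
For the algorithms, index the vectors by weight and store the negated least completion time. In a knapsack step, job $j$ then has length $w_j$ and weight $-p_j$. Say that one entry \emph{dominates} another if its weight is no smaller and its time is no larger. Any continuation of the second is then available to the first.

Modify Algorithm~\ref{alg:solve} as follows, under the hypothesis that all times in $A$ are at most $d_k$. Split $I$ by weight. If $A$ has no finite entry, return it. Otherwise, let $x^*$ be the largest index of a finite entry. Let $A'$ consist of the indices up to $x^*-w(I)$, and let $B$ consist of those in $(x^*-w(I),x^*]$. Keep only the entries of $\KS_I(A')$ with time at most $d_k$. These come from feasible extensions. An extension of an entry of $A'$ that ends after $d_k$ has weight at most $x^*$, so it is dominated by the entry at $x^*$, which belongs to $B$. By induction, all returned entries are achievable, and every feasible extension of an entry of $A$ is dominated by one of them. The running time analysis is unchanged.

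For the lower bound, take the instance of Lemma~\ref{lem:encode}. Its feasible sets have length at most $T$, and its optimal sets have length exactly $T$. Let $K$ be its total weight plus one, and let $0\le\theta<K$. Give job $j$ the weight $p_j$, the processing time $Kp_j-w_j$, and the due date $\min\{Kd_j,\,KT-\theta\}$. By~\eqref{eq:feas}, a set $S$ is feasible in the new instance if and only if it was feasible before and $Kp(S)-w(S)\le KT-\theta$. So the new optimum equals $T$ exactly when the old optimum is at least $\theta$. The new total weight is $P$, and a binary search on $\theta$ recovers the old optimum.
\end{proof}

\section{Conclusions}
\label{sec:concl}
The weighted problem of Lawler and Moore can be solved in $O(P^{3/2})$ time by elementary means, and a polynomial improvement on this bound is equivalent to truly subquadratic $(\min,+)$-convolution. With known convolution algorithms the time becomes $O(P^{1.495})$. Corollary~\ref{cor:exponent} determines the saving below $3/2$ only up to a constant factor, and the exact exponent remains open. Our hard instances contain jobs of very different lengths, so they do not rule out a running time of $n\cdot p_{\max}^{1+o(1)}$, where $p_{\max}$ is the largest processing time. It would also be interesting to find the corresponding threshold for a fixed number of parallel machines.

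\end{document}
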